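# Non-uniqueness for the three-dimensional semigeostrophic equations with continuous, almost constant density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the dual semigeostrophic equations on $\mathbb T^3$ with density bounded away from zero and infinity are not unique. The initial density is a stationary solution. It is continuous, smooth away from one point, and arbitrarily close to $1$ in $L^\infty$. No external force is used. Thus the analogue of Yudovich's theorem fails for this system.

## 1. Introduction

Let $J(x_1,x_2,x_3)=(-x_2,x_1,0)$. The dual semigeostrophic system on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ is

$$\partial_t\rho+\operatorname{div}\big(\rho\,J(x-Du)\big)=0,\qquad \det D^2u=\rho, \tag{SG}$$

where $u$ (usually written $P_t^*$) is convex and $u-|x|^2/2$ is periodic. A *weak solution* is a bounded, weak-* continuous curve of probability densities satisfying the first equation in distributions and the second in the Aleksandrov sense.

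**Previous results.** Global weak solutions go back to Benamou and Brenier [BB]. For densities bounded away from zero and infinity there is an extensive regularity theory; see [ACDF, Le]. In particular, $\partial_tu$ is Hölder continuous in space. Loeper [Lo1] proved this for densities close to $1$, and Cui, Gu, Le, Wang and Zhou [CGLWZ, Theorem 1.6] proved it in general.

Uniqueness has been known only under extra regularity. Loeper [Lo2] proved local existence for Dini continuous densities, and uniqueness among Hölder continuous solutions. Feldman and Tudorascu [FT] proved weak–strong uniqueness under uniform convexity. Uniqueness of weak solutions is stated as an open question in [Lo1, §9] and [Lo2, §4.1], and to our knowledge it has remained open. If the Monge–Ampère equation is replaced by its linearization at $|x|^2/2$, Yudovich's argument [Y] gives uniqueness for bounded densities. For (SG) the answer is negative.

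**Theorem.** *For every $\varepsilon_*\in(0,\frac12)$ there is a probability density $\bar\rho$ on $\mathbb T^3$ with the following properties.*

1. *$|\bar\rho-1|\le\varepsilon_*$, and $\bar\rho=1$ outside $B_{\varepsilon_*}$. The function $\bar\rho$ is smooth away from $0$, and $|\bar\rho(x)-\bar\rho(x')|\le C\,\big|\log|x-x'|\big|^{-1/8}$ whenever $|x-x'|\le\frac12$.*
2. *$\bar\rho$ is a stationary weak solution of (SG).*
3. *There is a global weak solution with $\rho_0=\bar\rho$ and $|\rho_t-1|\le\varepsilon_*$ such that $\rho_{t_n}\ne\bar\rho$ for a sequence $t_n\to0$.*

*Consequently the curves $t\mapsto\rho_{(t-s)_+}$, $s\ge0$, are pairwise distinct weak solutions with the same initial datum.*

These solutions have the regularity provided by the existing theory. Given $p<\infty$, they satisfy $u\in L^\infty_tW^{2,p}_x$ when $\varepsilon_*$ is small [Ca2]. By [DL], they are therefore continuous in time with values in $L^1$ and are transported by a measure-preserving flow. The Hölder estimate for $\partial_tu$ also applies to them.

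We do not claim that the second solution is continuous in space for $t>0$. The two-dimensional problem is not settled here. Indeed, the $C^{1,1}$ estimate of Mooney and Sen [MS] for planar steady states rules out the direct analogue of our construction.

**The mechanism.** The quadratic $\frac12(\Omega x_1^2+\Omega x_2^2+\Omega^{-2}x_3^2)$ has density $1$ for every $\Omega>0$, but small perturbations of it evolve $\Omega$ times faster than for $\Omega=1$. We nest infinitely many ellipsoidal shells, each of which increases $\Omega$ slightly and carries a weak instability. The amplitudes of the shells tend to zero, while their growth rates tend to infinity. A growing mode in one shell excites the next larger shell through its quadrupole field. In this way a disturbance comes out from arbitrarily small scales in bounded time.

We cannot follow a shell once it has left the linear regime, so we must exclude that its later motion cancels the signal it has already sent. Consecutive shells are chosen almost resonant, which makes the signal much larger than anything the uncontrolled region can produce. This requires estimates for the linearized Monge–Ampère operator that have the exact quadrupole decay and assume no modulus of continuity of the density in that region (Section 4).

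**Credit.** The idea that errors can cross infinitely many scales in finite time is due to Lorenz [Lor]. Vishik [V] used unstable vortices to prove non-uniqueness for the forced planar Euler equations. The unforced problem with unbounded vorticity was recently solved by Coiculescu [Co], Choi [Ch], and Hou, Qin, Song and Zhang [HQSZ]. We claim no novelty for the general scheme of an instability cascade followed by compactness, but we use no result from those papers. Smoothing a piecewise constant unstable vortex follows [CFMS], and passing from $L^2$ to $C^1$ growth bounds is in the spirit of [BGS]. The homotopy of densities is used as in [CGLWZ].

**Conventions.** There are two free parameters: a small number $\eta$, fixed in Section 6, and a large integer $k_0$, fixed last. All indices $k,n$ are at least $k_0$. Constants $C$ and exponents $\alpha,\beta\in(0,1)$ are independent of these parameters and indices. The notation $o(1)$ refers to the index tending to infinity.

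"Even" means invariant under $y\mapsto-y$. We write
$$\partial_\theta=Jy\cdot D,\qquad p(y)=(y_1-iy_2)^2 .$$
A function has *order $m$* if $\partial_\theta f=imf$. For a number $R>4$ fixed in Lemma 2.1, put
$$V_0=\{4<|y|<R\},\qquad V=\{3<|y|<2R\}.$$
Let $\mathcal H$ be the space of even functions in $L^2(V;\mathbb C)$, extended by zero, and let $\mathcal H_m$ be its subspace of order $m$.

## 2. An unstable spherical vortex

**Lemma 2.1.** *There are $R>4$ and a radial $\psi\in C_c^\infty(B_R)$, constant near $\overline{B_4}$, with the following property. Put $q=\Delta\psi$, $\omega=\psi'/r$, $b=q'/r$, where $r=|y|$, and*
$$\mathcal A_\infty=\partial_\theta(\omega-b\Delta^{-1}).$$
*On $\mathcal H_2$ this operator has an isolated, algebraically simple eigenvalue $\lambda_\infty$ with $\gamma:=\operatorname{Re}\lambda_\infty>0$. Its eigenfunction is a radial function times $\bar p$. Apart from $\lambda_\infty$ on $\mathcal H_2$ and $\bar\lambda_\infty$ on $\mathcal H_{-2}$, the spectrum on every $\mathcal H_m$ lies in $\{\operatorname{Re}z\le0.55\gamma\}$.*

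*Proof.* Fix a probability density $\vartheta\in C_c^\infty(-1,1)$. For small $a>0$ set
$$(r_1,r_2,r_3)=(a,4^{-1/3},1),\qquad j_1=\frac{3}{4(1-a^3)},\quad j_2=-1,\quad j_3=1-j_1 .$$
Then $\sum j_i=\sum j_ir_i^3=0$. Define $q$ by $q(0)=0$ and $dq=\sum j_i\,m_i$, where $m_i$ is the image of $\vartheta(\tau)d\tau$ under $\tau\mapsto r_ie^{a\tau}$. We have $\int dq=\int r^3dq=0$. Hence both $q$ and
$$\omega(r)=r^{-3}\int_0^rq\,s^2ds=\frac13\int_0^r\Big(1-\frac{s^3}{r^3}\Big)dq(s)$$
belong to $C_c^\infty(0,\infty)$. This determines $\psi$. A final dilation $\psi\mapsto L^2\psi(\cdot/L)$, which does not change the eigenvalues, puts the support of $D\psi$ in $V_0$ for some $R$.

On $\mathcal H_m$ the operator equals $imT$, where $T=\omega-b\Delta^{-1}$ is a compact perturbation of a self-adjoint operator. The non-real spectrum of $T$ therefore consists of isolated eigenvalues of finite multiplicity. On spherical harmonics of degree $l$, where $l$ is even and $l\ge|m|$, $T$ acts on radial profiles by
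$$g\mapsto\omega g+\frac{b}{2l+1}\int\frac{r_<^l}{r_>^{l+1}}\,g(s)s^2ds,\qquad r_<=\min(r,s),\quad r_>=\max(r,s).$$
Every generalized eigenfunction for a non-real eigenvalue has the form $g=q'r^{-3/2}\xi$ with $\xi$ bounded. So the non-real eigenvalues and their multiplicities are those of
$$\mathcal M_l\xi=\omega\xi+\frac1{2l+1}\int(r_</r_>)^{l+1/2}\,\xi\,dq\qquad\text{on }L^2(|dq|).$$

*Degree $l=2$.* Identify $L^2(|dq|)$ with $L^2(\vartheta\,d\tau)^3$. As $a\to0$, we have $(j_1,j_2,j_3)\to(\frac34,-1,\frac14)$, the values of $\omega$ on the three layers tend to $(0,\frac14,0)$, and $\mathcal M_2$ converges in norm. On triples of mean-zero functions the limit is real and diagonal. On triples of constants it is
$$\Big(\frac3{20}\Big)\oplus\begin{pmatrix}1/20&r_2^{5/2}/20\\-r_2^{5/2}/5&1/20\end{pmatrix},$$
whose non-real eigenvalues are $\frac1{20}\pm\frac i{10}r_2^{5/2}$. For small $a$, $\mathcal M_2$ thus has two simple eigenvalues near these, and the rest of its spectrum is arbitrarily close to $\mathbb R$. Orders $m=\pm2$ give a growth rate $\gamma$ that tends to $r_2^{5/2}/5$ as $a\to0$. Orders $m=\pm1$ give $\gamma/2$.

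*Degrees $l\ge4$.* Pair $\mathcal M_l\xi=\mu\xi$ with $\xi$ in $L^2(|dq|)$. Pairs of layers on which $dq$ has the same sign contribute a real number. By Cauchy–Schwarz,
$$|\operatorname{Im}\mu|\le\frac1{2l+1}\Big(\sqrt{j_3}\,(r_2e^{2a})^{9/2}+\sqrt{j_1}\,(ae^{2a}/r_2)^{9/2}\Big).$$
Thus $l|\operatorname{Im}\mu|$ is bounded, uniformly in $l$, by a quantity tending to $r_2^{9/2}/4$. Since $r_2^2<2/5$, this limit is less than half of $r_2^{5/2}/5$. It remains to fix $a$ small. ∎

## 3. The stationary solution

Set
$$\varepsilon_k=k^{-1/4},\qquad c_k=k^{-3/4},\qquad\delta_k=e^{-k},\qquad\kappa_k=\delta_k^5,$$
$$Q_c(y)=\tfrac12\big((1+c)(y_1^2+y_2^2)+(1+c)^{-2}y_3^2\big).$$
Note that $\det D^2Q_c=1$.

### One shell

Fix a radial $\chi\in C_c^\infty(B_R)$ equal to $1$ near $\overline{B_4}$. Define $\psi_k$, $\Phi_k$ and $q_k$ by
$$\psi_k=\psi+\varepsilon_k^{-1}\chi\,(Q_{c_k}-Q_0),\qquad\Phi_k=Q_0+\varepsilon_k\psi_k,\qquad\det D^2\Phi_k=1+\varepsilon_kq_k .$$
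Then $\Phi_k$ is uniformly convex. It equals $Q_0$ outside $B_R$, and equals $Q_{c_k}$ plus a constant in $B_4$. Hence $q_k\in C_c^\infty(V_0)$ and $\int q_k=0$.

These functions are even and axisymmetric. So $JD\psi_k=\omega_kJy$ and $JDq_k=b_kJy$ for smooth axisymmetric $\omega_k,b_k$. The functions $\psi_k,q_k,\omega_k,b_k$ depend smoothly on $(\varepsilon_k,c_k/\varepsilon_k)$ up to $(0,0)$, where they equal $\psi,q,\omega,b$.

For a convex function $u$, let
$$L_uv=\operatorname{div}(\operatorname{cof}D^2u\,Dv)=\operatorname{cof}D^2u:D^2v .$$
For compactly supported $f$, let $G_kf$ be the solution of $L_{\Phi_k}v=f$ in $\mathbb R^3$ that vanishes at infinity, and put $G_\infty=\Delta^{-1}$. Define
$$\mathcal A_k=\partial_\theta(\omega_k-b_kG_k)\quad\text{on }\mathcal H,\qquad Z_k=p-G_k(L_{\Phi_k}p).$$
The function $Z_k$ is even, has order $-2$, and solves $L_{\Phi_k}Z_k=0$. Moreover $\|Z_k-p\|_{C^2(\mathbb R^3)}\to0$.

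**Lemma 3.1.** *For large $k$ there are $\lambda_k\in\mathbb C$, $e_k\in\mathcal H_2$ and $\zeta_k\in\mathcal H_{-2}$ with*
$$\mathcal A_ke_k=\lambda_ke_k,\qquad\int\zeta_k\,\mathcal A_k\sigma=\lambda_k\int\zeta_k\sigma,\qquad\int\zeta_ke_k=1,$$
*and with the following properties.*

*(a) $\lambda_k\to\lambda_\infty$ and $|\lambda_{k+1}-\lambda_k|\le C/k$.*

*(b) If $w\in\mathcal H$ is real and $\int\zeta_kw=0$, then $\|e^{t\mathcal A_k}w\|_2\le Ce^{3\gamma t/5}\|w\|_2$ for $t\ge0$.*

*(c) The functions $e_k$ and $f_k:=b_k\partial_\theta\zeta_k$ lie in $C_c^\infty(V_0)$ and converge smoothly.*

*(d) $G_kf_k=d_kp+O(|y|^4)$ in $B_1$, uniformly in $k$. Both $d_k$ and $\int e_kZ_k$ have nonzero limits.*

*Proof.* Put $K_k=\partial_\theta b_kG_k$. By the energy estimate, $K_k$ converges in norm to the compact operator $\partial_\theta b\Delta^{-1}$, and
$$\|K_{k+1}-K_k\|+\|\omega_{k+1}-\omega_k\|_\infty\le C/k .$$
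Choose $m_0$ so that, for large $k$, $K_k$ has norm at most $\gamma/2$ on $\bigoplus_{|m|>m_0}\mathcal H_m$. Since $\omega_k\partial_\theta$ is skew-adjoint, $\|e^{t\mathcal A_k}\|\le e^{\gamma t/2}$ on that subspace. On each of the finitely many remaining $\mathcal H_m$, the operators $\mathcal A_k$ are bounded and converge in norm to $\mathcal A_\infty$. Lemma 2.1 and contour integration of the resolvent give (a), (b), and the $L^2$ convergence of $e_k$ and $\zeta_k$.

With $\mu_k=\lambda_k/(2i)$, the eigenvalue equations read
$$(\omega_k-\mu_k)e_k=b_kG_ke_k,\qquad(\omega_k-\mu_k)\zeta_k=G_k(b_k\zeta_k).$$
As $\operatorname{Im}\mu_k$ stays away from zero, elliptic regularity gives (c). The expansion in (d) holds because $G_kf_k$ is even and has order $-2$.

It remains to consider $k=\infty$. Write $\Delta^{-1}e_\infty=\varphi(r)\bar p$. Then $\varphi$ is a nontrivial solution of the regular linear ODE
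$$(\omega-\mu_\infty)(\varphi''+6\varphi'/r)=b\varphi\qquad\text{on }(0,\infty).$$
It is constant near $0$ and a multiple of $r^{-5}$ near infinity. By ODE uniqueness, neither constant vanishes. The integral $\int e_\infty p$ is a positive multiple of $\int_0^\infty(r^6\varphi')'dr$, so it is nonzero.

By the adjoint equation, $b\zeta_\infty$ is nonzero and solves the same equation as $e_\infty$, but has order $-2$. By simplicity of the eigenvalue, $f_\infty$ is a nonzero multiple of $e_\infty(y_1,-y_2,y_3)$. Hence $d_\infty$ is a nonzero multiple of $\varphi(0)$. ∎

### Nesting the shells

Define
$$\Sigma_k=\delta_k\operatorname{diag}\big((1+c_k)^{-1/2},(1+c_k)^{-1/2},1+c_k\big),\qquad S_{k_0}=\delta_{k_0}I,\quad S_{k+1}=S_k\Sigma_k .$$
Then $Q_{c_k}(\Sigma_ky)=\delta_k^2Q_0(y)$, and
$$S_k=\ell_k\operatorname{diag}(\Omega_k^{-1/2},\Omega_k^{-1/2},\Omega_k),\qquad\ell_{k+1}=\delta_k\ell_k,\qquad\Omega_k=\prod_{k_0\le j<k}(1+c_j).$$

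To work *at level $k$* means to replace a density $\rho(x)$ by $\rho(S_ky)$ and a potential $u(x)$ by $\ell_k^{-2}u(S_ky)$. We keep the same letters. This preserves the Monge–Ampère equation, and the particle equation $\dot x=J(x-Du)$ becomes
$$\dot y=Jy-\Omega_kJDu(y). \tag{3.1}$$

On the cell $[-\frac12,\frac12]^3$ set
$$\bar u^n=\tfrac12|x|^2+\sum_{k=k_0}^n\ell_k^2\varepsilon_k\,\psi_k\circ S_k^{-1},\qquad\bar\rho^n=1+\sum_{k=k_0}^n\varepsilon_k\,q_k\circ S_k^{-1},$$
and extend the sums periodically. By induction, at level $k$ we have $\bar u^k=\Phi_k+\text{const}$ on $B_{1/(2\delta_k)}$, and all later terms are supported in $B_{3R\delta_k}$. Thus $\bar u^n$ is convex and $\det D^2\bar u^n=\bar\rho^n$. The velocity is azimuthal and the density is axisymmetric, so $\bar\rho^n$ is stationary. Our initial datum is the uniform limit $\bar\rho=\lim\bar\rho^n$.

Put $s_k=\varepsilon_k\Omega_k$ and $\gamma_k=\operatorname{Re}\lambda_k$. The growth rate of shell $k$ will be $s_k\gamma_k$. By Lemma 3.1(a),
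$$\frac{s_{k+1}}{s_k}=1+c_k+O(1/k),\qquad\frac{s_{k+1}\gamma_{k+1}}{s_k\gamma_k}=1+c_k+O(1/k),\qquad\sum_k\frac{k}{s_k}<\infty. \tag{3.2}$$

## 4. Elliptic estimates across scales

### Tools

We use four known results.

**(T1)** [CE, Ca1, Ca2] A probability density with $\frac12\le\rho\le2$ has a potential $u[\rho]$ as in (SG), unique up to a constant. It has a universal local $C^{1,\alpha}$ bound and a universal modulus of strict convexity, and it is smooth if $\rho$ is. In particular, weak-* convergence of such densities implies uniform convergence of $Du[\rho]$.

**(T2)** Let $\frac12I\le D^2w_0\le2I$ in $B_1$. Let $w,w'$ be smooth convex functions such that $\operatorname{osc}(w-w_0)$ and $\operatorname{osc}(w'-w_0)$ are below a small universal constant. Suppose their Hessian determinants lie in $[\frac12,2]$ and are bounded in $C^1$. Then $D^2w$ and $D^2w'$ are bounded in $C^{1/2}(B_{1/2})$, and
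$$\|D(w-w')\|_{C^{1,1/2}(B_{1/4})}\le C\big(\operatorname{osc}(w-w')+\|\det D^2w-\det D^2w'\|_{C^1}\big).$$
This is Caffarelli's interior $C^{2,\alpha}$ estimate [Ca2], followed by the Schauder estimate for $w-w'$. We also use it after rescaling.

In the next two statements, $u$ is a smooth potential as in (T1).

**(T3)** [CG] Nonnegative solutions of $L_uv=0$ satisfy a Harnack inequality on sections of $u$, with a universal constant.

**(T4)** The Dirichlet Green function $g_B$ of $-L_u$ in any ellipsoid $B$ satisfies
$$\int_Eg_B(x,y)\,dx\le C|E|^{2/3}\qquad(y\in B,\ E\subset B).$$
Indeed, $g_B$ is dominated by the Green function $g_S$ of a section containing $B$, and $|\{g_S(\cdot,y)>t\}|\le Ct^{-3}$. See [Le, Chapter 14] or [CGLWZ, Remark 2.5 and Lemma 2.6(i)].

We repeatedly use the following consequence of Harnack's inequality: the oscillation of a solution on the middle sphere of an annulus is at most a fixed fraction of its oscillation on the annulus.

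Let $G_u$ be the inverse of $L_u$ on mean-zero functions on the torus, with values taken modulo constants. It is symmetric. For smooth densities $\rho^{(0)},\rho^{(1)}$ and their linear interpolation $\rho^{(s)}$, the implicit function theorem gives
$$u[\rho^{(1)}]-u[\rho^{(0)}]=\int_0^1G_{u[\rho^{(s)}]}\big(\rho^{(1)}-\rho^{(0)}\big)\,ds. \tag{4.1}$$

**Lemma 4.1.** *If $f$ has mean zero and is supported in $\{|x|<\frac18\}$, then*
$$\operatorname{osc}G_uf\le C\|f\|_\infty|\operatorname{supp}f|^{2/3}.$$
*This inequality is unchanged when written at any level.*

*Proof.* Let $v=G_uf$ and $B=B_{1/4}$. By (T4) in $B$ and the maximum principle outside $B$,
$$\operatorname{osc}v\le\operatorname{osc}_{\partial B}v+C\|f\|_\infty|\operatorname{supp}f|^{2/3}.$$
By (T1), (T3) and a Harnack chain, $\operatorname{osc}_{\partial B}v$ is at most a universal fraction of $\operatorname{osc}v$. The last assertion follows from $\det S_k=\ell_k^3$. ∎

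### Densities with an uncontrolled core

Fix a large constant $C_0$, depending only on $R$ and $\sup_k\|q_k\|_\infty$. A density is *$n$-admissible with core radius $r\in[\delta_n,\delta_n^{2/3}]$* if
$$\rho=\bar\rho^n+\sum_{k=k_0}^n\varepsilon_k\,\sigma_k\circ S_k^{-1}+\varepsilon_n\,g\circ S_n^{-1},$$
where $\sigma_k\in C_c^\infty(V)$ and $g\in C_c^\infty(\mathbb R^3)$ are even, have mean zero, and satisfy
$$N_k:=\|\sigma_k\|_{C^1}\le(\ell_n/\ell_k)^4,\qquad\operatorname{supp}g\subset\overline{B_r},\qquad|g|\le C_0,\qquad|\operatorname{supp}g|\le C_0\delta_n^3 .$$
No bound on derivatives of the core $g$ is assumed.

For the rest of this section $\rho$ is such a density and $u=u[\rho]$. Put $r_n=r$, and $r_k=3R\delta_k$ for $k<n$. Define
$$\nu_k=N_k+\delta_k,\qquad\mathrm{Out}_k=\sum_{j<k}(\ell_j/\ell_k)^3N_j\le C\delta_k .$$
Let $\rho^k$ be obtained from $\rho$ by replacing it with $1$ on the level-$k$ ball $B_1$, and put $u^k=u[\rho^k]$.

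**Lemma 4.2.** *At each level $k\le n$:*

*(a) $\operatorname{osc}(u-u^k)\le C\varepsilon_k\delta_k^2$ and $\operatorname{osc}(u^k-\bar u^k)\le C\varepsilon_k\nu_k$.*

*(b) $\|D(u^k-Q_{c_k})\|_{C^{1,1/2}(B_2)}\le C\varepsilon_k\nu_k$.*

*(c) $|D^2u-D^2\Phi_k|\le C\varepsilon_k\nu_k^{1/2}$ for $\nu_k^{1/4}\le|y|\le1/(4\delta_k)$. Also $D^2u$ is bounded in $C^{1/2}(\{\frac12\le|y|\le3R\})$.*

*(d) $|D^2u-D^2u^k|\le C\varepsilon_k(r_k/|y|)^{2+\alpha}$ for $2r_k\le|y|\le1$.*

*Proof.* The difference $\rho-\rho^k$ has mean zero and is bounded by $C\varepsilon_k$. Its support lies in $\overline{B_{r_k}}$ and has volume at most $C\delta_k^3$. So (4.1) and Lemma 4.1 give the first bound in (a). Applied to each $\sigma_j$ separately, they give
$$\operatorname{osc}(u^k-\bar u^k)\le C\sum_{j\le k}\varepsilon_j(\ell_j/\ell_k)^2N_j\le C\varepsilon_k(N_k+\mathrm{Out}_k).$$
Here we used $\varepsilon_j/\varepsilon_k\le\ell_j/\ell_k$. This proves (a).

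Part (b) follows from (a) and (T2). So does (c), using balls of radius $\frac14\min(|y|,1)$ centered at $y$. These balls avoid $B_{r_k}$, and the factor $\varepsilon_k$ supplies the smallness required in (T2).

For (d), let $u^{(s)}$ be the potential of $\rho^k+s(\rho-\rho^k)$. It also satisfies the first bound in (a). By (T2) on the balls $B_{|y|/4}(y)$, the operator $L_{u^{(s)}}$ is uniformly elliptic for $2r_k\le|y|\le1$.

The function $v=G_{u^{(s)}}(\rho-\rho^k)$ solves the homogeneous equation on the whole complement of $\overline{B_{r_k}}$ in the torus. By the maximum principle and Harnack's inequality on dyadic annuli, its oscillation outside $B_t$ is at most $C\varepsilon_kr_k^2(r_k/t)^\alpha$ for $r_k\le t\le1$. By (4.1), the same holds for $u-u^k$. A second application of (T2) gives (d). ∎

Since $D^2u$ is not controlled in the core, we make comparison functions constant there. Fix a smooth radial $\chi_1$ that vanishes on $B_1$ and equals $1$ outside $B_2$. For even $H$ with $|D^2H|\le1$, set
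$$H^{[t]}=H(0)+\chi_1(y/t)\,(H-H(0)).$$
Because $DH(0)=0$, we have $|D^2H^{[t]}|\le C$ and $|H^{[t]}-H|\le Ct^2$.

**Lemma 4.3.** *At level $k\le n$, let $h$ be even with $L_uh=0$ in $B_2$. Let $\tilde h$ solve $L_{u^k}\tilde h=0$ in $B_1$ with $\tilde h=h$ on $\partial B_1$. Then*
$$\|h-\tilde h\|_{L^\infty(B_1)}+\operatorname{osc}_{B_{r_k}}h\le Cr_k^2\operatorname{osc}_{B_2}h .$$

*Proof.* Assume $\operatorname{osc}_{B_2}h=1$. Schauder estimates for $h$ near $\partial B_1$, and then for $\tilde h$, give $|D^2\tilde h|\le C$ in $B_1$. Put $\hat h=\tilde h^{[2r_k]}$. Then $L_u\hat h=0$ in $B_{2r_k}$, and Lemma 4.2(b),(d) gives $|L_u\hat h|\le C(r_k/|y|)^{2+\alpha}$ in the rest of $B_1$. Applying (T4) to dyadic annuli,
$$|h-\hat h|\le C\sum_{j\ge1}2^{-j(2+\alpha)}(2^jr_k)^2\le Cr_k^2 .$$
Both assertions follow. ∎

**Lemma 4.4.** *At level $k\le n$, let $\nu\in[\nu_k,2]$ and $R_\nu=6R\nu^{-1/8}$. Suppose $H$ is even and that, in $B_{R_\nu}$,*
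$$|D^2H|\le1,\qquad L_uh=L_{\Phi_k}H,\qquad\operatorname{osc}(h-H)\le1 .$$
*Then $\operatorname{osc}_{B_{3R}}(h-H)\le C\nu^{\beta_0}$ for a universal $\beta_0\in(0,1)$.*

*Proof.* Take $t=\nu^{1/4}$. By Lemma 4.2(c), $|L_u(h-H^{[t]})|$ is at most $C$ in $B_{2t}$ and at most $C\nu^{1/2}$ in $B_{R_\nu}\setminus B_{2t}$. By (T4), we can write $h-H^{[t]}=h_1+h_2$ with
$$|h_1|\le C(t^2+R_\nu^2\nu^{1/2})\le C\nu^{1/4},\qquad L_uh_2=0,\qquad\operatorname{osc}h_2\le C .$$
The operator is uniformly elliptic for $2\le|y|\le R_\nu$. The maximum principle and Harnack's inequality on dyadic annuli give $\operatorname{osc}_{B_{3R}}h_2\le CR_\nu^{-\alpha}$. ∎

### Interaction of the shells

At level $k$ put $\phi_k=(u-\Phi_k)/\varepsilon_k$, and let $V^+=\{\frac52<|y|<\frac52R\}$. With a large universal $C_1$ and a small universal $\beta$, define
$$\mathrm{In}_n=\delta_n^3r^2,\qquad\mathrm{In}_k=C_1\kappa_k(N_{k+1}+\mathrm{In}_{k+1})\quad(k<n),$$
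$$\mathcal R_k=\nu_k^\beta N_k+\mathrm{In}_k+\mathrm{Out}_k .$$

**Proposition 4.5.**

*(a) For every $k\le n$, $\ \|D(\phi_k-G_k\sigma_k)\|_{C^1(V^+)}\le C\mathcal R_k$.*

*(b) For $k=n-1$, with $\tilde d_k=\varepsilon_nd_k/(\varepsilon_k(1+c_k))$,*
$$\Big|\int f_k(\phi_k-G_k\sigma_k)-\kappa_k\tilde d_k\int\sigma_nZ_n\Big|\le C\big(\delta_n^\beta N_k+\mathrm{Out}_k+\kappa_k\mathcal R_n\big).$$

*(c) At level $n$, $\ |Du-DQ_{c_n}|\le C\varepsilon_n^{1/2}\delta_n+C\varepsilon_n\nu_n|y|$ in $B_1$.*

*Proof.* Apply (4.1) between $\bar\rho^n$ and $\rho$. All intermediate densities are admissible, with smaller $N_j$. For (a) and (b) it therefore suffices to prove the estimates with $\phi_k$ replaced by
$$v=\varepsilon_k^{-1}G(\rho-\bar\rho^n),$$
where $G$ is the inverse operator of any intermediate potential, written at level $k$. Split
$$v=v^{\rm out}+v^{\rm self}+v^{\rm in}$$
according to the sources: the $\sigma_j$ with $j<k$; $\sigma_k$ itself; and the $\sigma_j$ with $j>k$ together with $g$. Let $V_1=\{2<|y|<3R\}$.

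*(a)* Lemma 4.1 gives $\operatorname{osc}v^{\rm out}\le C\,\mathrm{Out}_k$. Schauder estimates in $V_1$ then bound its derivatives on $V^+$.

Next, $\operatorname{osc}v^{\rm self}+\|G_k\sigma_k\|_{C^{2,1/2}(\mathbb R^3)}\le CN_k$. Lemma 4.4 gives
$$\operatorname{osc}_{B_{3R}}(v^{\rm self}-G_k\sigma_k)\le C\nu_k^{\beta_0}N_k .$$
Interpolating with the Schauder bound $\|Dv^{\rm self}\|_{C^{1,1/2}(V^+)}\le CN_k$ gives the required estimate for this term.

We treat $v^{\rm in}$ by duality. Let $f\in C_c^\infty(V_1)$ be even, of mean zero, with $|f|\le1$. Then $h=Gf$ has oscillation at most $C$ and solves the homogeneous equation in $B_2$. Apply Lemma 4.3 successively at levels $k,k+1,\dots,n$, changing only the independent variable. The oscillation of $h$ is at most

- $C^{j-k}(\ell_j/\ell_k)^2$ on the support of the $j$-th source, for $j>k$;
- $C^{n-k+1}(\ell_n/\ell_k)^2r^2$ on the core.

These sources have mean zero. Their $L^1$ norms at level $k$ are at most $C(\ell_j/\ell_k)^3N_j$ and $C(\ell_n/\ell_k)^3\delta_n^3$, respectively. By symmetry of $G$, we get $|\int fv^{\rm in}|\le C\,\mathrm{In}_k$ if $C_1$ is large. Since $v^{\rm in}$ is even, its distance from the constants in $L^1(V_1)$ is at most $C\,\mathrm{In}_k$. It solves the homogeneous equation in $V_1$, so interior estimates complete the proof of (a).

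*(b)* Now $k=n-1$, so $\nu_k\le C\delta_n$. The outer and self terms are bounded as in (a). Put $h=Gf_k$ and $h^*(y)=\delta_k^{-2}h(\Sigma_ky)$. By symmetry of $G$,
$$\int f_kv^{\rm in}=\frac{\varepsilon_n}{\varepsilon_k}\kappa_k\int(\sigma_n+g)h^*, \tag{4.2}$$
and $|\int gh^*|\le C\,\mathrm{In}_n$ as above. We must identify $h^*$ on $V$.

Lemma 4.4 gives $\operatorname{osc}_{B_{3R}}(h-G_kf_k)\le C\delta_n^{\beta_0}$. Let $\tilde h$ be as in Lemma 4.3. By Lemma 4.2(b) and Schauder estimates,
$$|D^2(\tilde h-G_kf_k)|\le C\delta_n^{\beta_0}\quad\text{in }B_{1/2}.$$
Evenness, Lemma 4.3 and Lemma 3.1(d) now give
$$h=\text{const}+d_kp+O\big(\delta_n^2+\delta_n^{\beta_0}|y|^2+|y|^4\big)\quad\text{in }B_{1/2}.$$
Rescaling, and using that $Z_n-p$ is bounded,
$$h^*-\frac{d_k}{1+c_k}Z_n=\text{const}+O\big(1+\delta_n^{\beta_0}|y|^2+\delta_n^2|y|^4\big).$$
The error is bounded on $B_{R_\nu}$ for $\nu=\max(\nu_n,\delta_n^{\beta_0})$. By Lemma 4.4 at level $n$, the left side therefore has oscillation at most $C\nu_n^{\beta_0^2}$ on $B_{3R}$. Inserting this in (4.2) and using $\int\sigma_n=0$ proves (b).

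*(c)* The function $u$ is convex and $D^2u^n$ is bounded in $B_2$. Comparing difference quotients gives
$$|Du-Du^n|\le C\big(\operatorname{osc}(u-u^n)\big)^{1/2}\quad\text{in }B_1 .$$
Now use Lemma 4.2(a),(b) and $Du^n(0)=0$. ∎

## 5. Approximate solutions

Fix $M>k_0$. For a radial mollifier $\Theta_M$ put
$$u^{\rm reg}[\rho]=\bar u^M+\Theta_M*(u[\rho]-\bar u^M).$$
We choose the support of $\Theta_M$ so small that $|Du^{\rm reg}[\rho]-Du[\rho]|\le1/M$ for all densities in (T1), and that Proposition 4.5 holds for $u^{\rm reg}$ for all $n\le M$, with $V$ in place of $V^+$.

This is possible because only finitely many levels are involved. Convolution does not increase the norm in (a) when we pass from $V^+$ to $V$. For small support, it changes $G_k\sigma_k$ by at most $\delta_MN_k$ in $C^2$, and it changes $D(\phi_k-G_k\sigma_k)$ by at most $\delta_M\mathcal R_k$ in $L^\infty(V)$. These errors are absorbed in (a) and (b). Part (c) is preserved by the uniform $C^{1,\alpha}$ bound in (T1). From now on $\phi_k$ is defined using $u^{\rm reg}$.

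Let $\rho=\rho^{[M]}$ be an even global solution of
$$\partial_t\rho+J(x-Du^{\rm reg}[\rho])\cdot D\rho=0,\qquad\rho_0=\bar\rho^M+2\varepsilon_MM^{1/3}\kappa_M\,(\operatorname{Re}e_M)\circ S_M^{-1}. \tag{5.1}$$
Such a solution exists, smooth in $x$ and $C^1$ in $t$. Indeed, the velocity is divergence-free, is bounded in every $C^m$, and depends continuously on $\rho$ in the weak-* topology. One freezes it on short time intervals and applies Arzelà–Ascoli. The density is transported by a smooth volume-preserving flow, so $|\rho-1|\le C\varepsilon_{k_0}$.

Call the particles that start in $S_kV_0$ the *particles of shell $k$*. Suppose that those of each shell $k\le n$ lie in $V$ at level $k$, and that those of all later shells lie in $B_r$ at level $n$. Since the flow preserves volume, $\rho$ then has the form required for $n$-admissibility. The mean-zero conditions and the bounds on $g$ hold automatically. Only the bounds on $N_k$ and $r$ need to be checked.

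While $\rho$ is $n$-admissible, decompose
$$\sigma_k=2\operatorname{Re}(z_ke_k)+w_k,\qquad z_k=\int\zeta_k\sigma_k .$$
Then $\int\zeta_kw_k=0$. Put $\Lambda_k=s_k\lambda_k+2i(\Omega_k-1)$. Derivatives of norms below are upper right Dini derivatives.

**Lemma 5.1.** *There are norms $W_k$ of $w_k$, uniformly equivalent to $\|w_k\|_{C^1}$, such that for $k\le n$,*
$$|\dot z_k-\Lambda_kz_k|\le Cs_k\mathcal R_k,\qquad\dot W_k\le s_k\big(\tfrac23\gamma W_k+C\mathcal R_k\big). \tag{5.2}$$
*For $k=n-1$ we also have*
$$|\dot z_k-\Lambda_kz_k-s_n\kappa_k\Gamma_nz_n|\le Cs_n\big(\delta_n^\beta N_k+\mathrm{Out}_k+\kappa_k(W_n+\mathcal R_n)\big), \tag{5.3}$$
*where $\Gamma_n$ are constants with $\Gamma_n\to\Gamma\ne0$.*

*Proof.* Let $\mathcal D=s_k^{-1}(\partial_t-(\Omega_k-1)\partial_\theta)$. By (3.1),
$$\mathcal D\sigma_k=\mathcal A_k\sigma_k+F,\qquad F=-b_k\partial_\theta(\phi_k-G_k\sigma_k)+JD\phi_k\cdot D\sigma_k .$$
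Proposition 4.5(a) gives
$$\|D\phi_k\|_{C^1(V)}\le C(N_k+\mathcal R_k). \tag{5.4}$$
Since $N_k\le1$ and $N_k^2\le\mathcal R_k$, it follows that $\|F\|_2\le C\mathcal R_k$. The first inequality in (5.2) now follows from
$$\dot z_k=\Lambda_kz_k+s_k\int\zeta_kF .$$

For $k=n-1$, integration by parts gives
$$\int\zeta_kF=\int f_k(\phi_k-G_k\sigma_k)+O(\delta_nN_k).$$
Also $\int\sigma_nZ_n=z_n\int e_nZ_n+O(\|w_n\|_2)$, because $Z_n$ has order $-2$. Proposition 4.5(b) yields (5.3) with
$$\Gamma_n=\frac{s_{n-1}}{s_n}\,\tilde d_{n-1}\int e_nZ_n .$$
The limit of $\Gamma_n$ is nonzero by Lemma 3.1(d).

It remains to estimate $w=w_k$, which solves
$$\mathcal Dw=\mathcal A_kw+F-2\operatorname{Re}\Big(e_k\int\zeta_kF\Big).$$
By Lemma 3.1(b), the norm $\|w\|_{(k)}=\sup_{t\ge0}e^{-3\gamma t/5}\|e^{t\mathcal A_k}w\|_2$ is uniformly equivalent to $\|w\|_2$. It is invariant under rotations about the axis. Duhamel's formula gives
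$$s_k^{-1}\tfrac d{dt}\|w\|_{(k)}\le\tfrac35\gamma\|w\|_{(k)}+C\mathcal R_k .$$

For the derivatives, write the same equation as a transport equation:
$$\mathcal Dw-\omega_k\partial_\theta w-JD\phi_k\cdot Dw=F',\qquad\|F'\|_{C^1}\le C\|w\|_{C^{1/2}}+C\mathcal R_k .$$
The operator $\partial_\theta$ commutes with $\omega_k\partial_\theta$, and the rotation terms do not change $|Dw|$. Differentiating along characteristics and using (5.4),
$$s_k^{-1}\tfrac d{dt}\|\partial_\theta w\|_\infty\le C\|w\|_{C^{1/2}}+C\mathcal R_k,$$
$$s_k^{-1}\tfrac d{dt}\|Dw\|_\infty\le C\|\partial_\theta w\|_\infty+C\|w\|_{C^{1/2}}+C\mathcal R_k .$$
Put $\|w\|_*=\|Dw\|_\infty+K\|\partial_\theta w\|_\infty$ with $K$ a large constant. Interpolating $C^{1/2}$ between $L^2$ and $C^1$, we get
$$s_k^{-1}\tfrac d{dt}\|w\|_*\le\tfrac12\gamma\|w\|_*+C\|w\|_{(k)}+C\mathcal R_k .$$
Take $W_k=\|w\|_{(k)}+c\|w\|_*$ with $c>0$ a small constant. ∎

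Set $X_k=|z_k|+W_k$. It is uniformly comparable to $N_k$, and
$$\dot X_k\le s_k(\gamma_kX_k+C\mathcal R_k). \tag{5.5}$$

## 6. The cascade

Let $\pi_{k,n}=\prod_{j=k}^n(j\kappa_j)$, with $\pi_{n,n-1}=1$. We say that **state $n$** holds at a given time if:

1. $|z_n|\ge n^{1/3}\kappa_n$ and $W_n\le|z_n|$.
2. $X_k\le\pi_{k,n}$ for all $k\le n$.
3. For $k\le n$, each particle of shell $k$ has changed its level-$k$ radius by at most $\sum_{j>n}\delta_j$ since time $0$. The particles of all later shells lie in $B_{3R\delta_n}$ at level $n$.

State $M$ holds at time $0$.

**Proposition 6.1.** *One can fix $\eta>0$ and then $k_0$, independently of $M$, so that the following holds for $k_0<n\le M$. If state $n$ holds at time $t_*$, then at some time in $[t_*,t_*+Cn/s_n]$ state $n-1$ holds and $|z_n|\ge\eta/2$.*

*Proof.* Use the time $\tau=s_n(t-t_*)$, and denote $d/d\tau$ by a prime. Define
$$E(\tau)=|z_n(0)|e^{\gamma_n\tau},\qquad Y=\max_{k<n}\frac{X_k}{\pi_{k,n-1}},\qquad r(\tau)=C_2\varepsilon_n^{-1/2}\delta_ne^{\gamma\tau/20},$$
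where the universal constant $C_2$ is chosen in Step 3. Define $T$ by $E(T)=\eta$. Since $n^{1/3}\kappa_n\le E(0)\le n\kappa_n$, we have
$$4n\le\gamma_nT\le5n,\qquad Y(0)\le n\kappa_n\le n^{2/3}E(0).$$
In particular, $r(\tau)\le\delta_n^{2/3}$ on $[0,T]$.

We argue by continuity. Consider an interval $[0,\tau_*]\subset[0,T]$ on which

- $X_n\le4E$ and $Y\le1$;
- the particles of each shell $k\le n$ have changed their level-$k$ radius by at most $3/4$ since $t=0$;
- the particles of all later shells lie in $B_{r(\tau)}$ at level $n$.

For small $\eta$, the density is $n$-admissible on this interval, because $C\pi_{k,n-1}\le(\ell_n/\ell_k)^4$ for $k<n$. Moreover
$$\mathrm{In}_n=C_2^2n^{1/4}\kappa_ne^{\gamma\tau/10}\le Cn^{-1/12}e^{-\gamma\tau/2}E. \tag{6.1}$$
Steps 1–3 strictly improve the three assumptions, so they hold up to time $T$.

*Step 1: the outer shells stay small.* The definition of $\mathrm{Out}_k$, and downward induction in the definition of $\mathrm{In}_k$, give
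$$\mathrm{Out}_k\le C\delta_k\pi_{k,n-1}Y\quad(k\le n),\qquad\mathrm{In}_k\le C\pi_{k,n-1}\Big(\frac Yk+\frac En\Big)\quad(k<n). \tag{6.2}$$
For $k<n$ we have $\nu_k^\beta\le1/k$. Since $1/k=o(c_k)$, (3.2) implies
$$s_k(\gamma_k+C/k)\le(1-c_n/2)\,s_n\gamma_n .$$
Hence (5.5) gives $Y'\le(1-c_n/2)\gamma_nY+CE/n$, and so
$$Y\le\big(n^{2/3}e^{-c_n\gamma_n\tau/2}+Cn^{-1/4}\big)E. \tag{6.3}$$
The right side is increasing in $\tau$, and $c_n\gamma_nT/2\ge2n^{1/4}$. Thus $Y\le\frac12$. We also get $Y\le nE$.

*Step 2: shell $n$ follows its unstable mode.* By (6.1)–(6.3),
$$\mathcal R_n/E\le C\big(E^\beta+\delta_n^\beta+n\delta_n+n^{-1/12}e^{-\gamma\tau/2}\big).$$
Therefore
$$\int_0^{\tau_*}\frac{\mathcal R_n}E\,d\tau\le C\eta^\beta+o(1). \tag{6.4}$$
Integrating (5.2), we obtain
$$\Big|\frac{|z_n|}E-1\Big|\le C\eta^\beta+o(1),\qquad\frac{W_n}E\le1+C\eta^\beta+o(1),\qquad\int_0^{\tau_*}\frac{W_n}E\,d\tau\le C. \tag{6.5}$$
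For small $\eta$ and large $k_0$, this gives $X_n\le3E$ and $|z_n|\ge E/2$.

*Step 3: the particles stay confined.* Azimuthal motion does not change $|y|$. By (3.1) and Proposition 4.5(c), a core particle satisfies, at level $n$,
$$|y|'\le C\varepsilon_n^{-1/2}\delta_n+C\nu_n|y|,$$
with $C$ independent of $C_2$. Take $\eta$ so small that $C\nu_n\le\gamma/20$. Then $|y|\le r(\tau)/2$ if $C_2$ is large.

By (5.4), a particle of shell $k\le n$ changes its radius by at most $C\int(N_k+\mathcal R_k)\,d\tau$ during this interval. For $k=n$ this is at most $C\eta$. For $k<n$ it is at most $CT\pi_{k,n-1}\le\delta_n$. The total displacements are thus below $\frac12$, and the continuity argument closes.

At time $T$, the particles of shell $n$ and of the core lie in $B_{2R}$ at level $n$, hence in $B_{3R\delta_{n-1}}$ at level $n-1$. Together with $Y\le1$, this proves conditions 2 and 3 of state $n-1$.

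*Step 4: the next shell is excited.* Let $k=n-1$ and $\Xi=(\Lambda_n-\Lambda_k)/s_n$. Since $(\Omega_n-\Omega_k)/s_n=(1+o(1))c_n/\varepsilon_n$, (3.2) and Lemma 3.1(a) give
$$|\Xi|=(2+o(1))\,n^{-1/2},\qquad\operatorname{Re}\Xi\ge c_n\gamma_n/2 .$$
Step 1 gives $N_k\le Cn^2\kappa_kE$ and $\mathrm{Out}_k\le Cn^2\delta_n\kappa_kE$. Put
$$v=z_k-\kappa_k\Gamma_nz_n/\Xi .$$
The terms linear in $z_n$ cancel in the equation for $v$. By (5.2) and (5.3),
$$\Big|v'-\frac{\Lambda_k}{s_n}v\Big|\le C\kappa_k\big(W_n+n^{1/2}\mathcal R_n+n^2\delta_n^\beta E\big),\qquad|v(0)|\le Cn^2\kappa_kE(0).$$
Divide by $E$ and integrate, using (6.4), (6.5) and $T\operatorname{Re}\Xi\ge2n^{1/4}$. We find
$$\frac{|v(T)|}{\eta\kappa_k}\le Cn^2e^{-2n^{1/4}}+C+n^{1/2}\big(C\eta^\beta+o(1)\big).$$
By the definition of $v$ and (6.5),
$$|z_k(T)|\ge\eta\,\kappa_k\,n^{1/2}\Big(\frac{|\Gamma|}2-C\eta^\beta-o(1)\Big).$$
Fix $\eta$ so that the earlier smallness conditions hold and $C\eta^\beta\le|\Gamma|/4$. For large $k_0$ we get $|z_k(T)|\ge k^{1/3}\kappa_k$.

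Finally, $\mathcal R_k\le C\kappa_kE$ and $W_k(0)\le Cn^2\kappa_kE(0)$. By (5.2),
$$W_k(T)\le e^{2\gamma T/3}W_k(0)+C\kappa_k\eta\le C\kappa_k\le|z_k(T)| .$$
This is condition 1 of state $n-1$. The elapsed time is $T/s_n\le Cn/s_n$. ∎

## 7. Proof of the Theorem

Take $k_0$ as in Proposition 6.1, and so large that $C\varepsilon_{k_0}\le\varepsilon_*$ and $R\delta_{k_0}\le\varepsilon_*$.

**Property 1.** The terms in $\bar\rho-1=\sum\varepsilon_k\,q_k\circ S_k^{-1}$ are smooth, and their disjoint supports shrink to the origin. Since $\|S_k^{-1}\|\le e^{k^2}$,
$$|\bar\rho(x)-\bar\rho(x')|\le C\big(e^{k^2}|x-x'|+k^{-1/4}\big)\quad\text{for every }k .$$
Choosing $k^2\approx\frac12\big|\log|x-x'|\big|$ gives the stated modulus of continuity. The other assertions follow from the choice of $k_0$.

**Property 2.** Each $\bar\rho^n$ is stationary. We have $\bar\rho^n\to\bar\rho$ uniformly, and $Du[\bar\rho^n]\to Du[\bar\rho]$ uniformly by (T1). So $\bar\rho$ is stationary.

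**Property 3.** Apply Proposition 6.1 to $\rho^{[M]}$ successively for $n=M,M-1,\dots,k_0+1$. This gives times
$$t_n^M\le\bar t_n:=C\sum_{j\ge n}\frac j{s_j}$$
at which $|z_n|\ge\eta/2$. By (3.2), $\bar t_n\to0$. Since $\zeta_n$ annihilates axisymmetric functions,
$$\Big|\int_V\zeta_n(y)\,\rho^{[M]}(t_n^M,S_ny)\,dy\Big|\ge\frac{\varepsilon_n\eta}2 . \tag{7.1}$$

The densities $\rho^{[M]}$ and their velocities are uniformly bounded. So a subsequence converges weak-*, locally uniformly in time, to a weak-* continuous curve $\rho_t$ with $|\rho_t-1|\le\varepsilon_*$. By (5.1), $\rho_0=\bar\rho$. By (T1) and the choice of $\Theta_M$, the velocities converge uniformly in $x$, at each time, to $J(x-Du[\rho_t])$. Hence $\rho$ is a global weak solution of (SG).

Passing to a diagonal subsequence, we may assume that $t_n^M\to t_n\le\bar t_n$ for every $n>k_0$. Then (7.1) holds for $\rho_{t_n}$. The same integral vanishes for the axisymmetric density $\bar\rho$. Therefore $\rho_{t_n}\ne\bar\rho$, and $t_n\to0$.

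Finally, each delayed curve $t\mapsto\rho_{(t-s)_+}$ is a weak solution, because $\bar\rho$ is stationary. The infimum of the times at which it differs from $\bar\rho$ is exactly $s$, so these solutions are pairwise distinct. ∎
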